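\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\I}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zsd}{\mathbf{Z}}
\newcommand{\Fsd}{\mathbf{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\FG}{F_{\rm GUE}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

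\title[The O'Connell--Yor polymer with arbitrary drifts]{Free energy fluctuations for the O'Connell--Yor polymer with arbitrary drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all limit laws of the free energy of the O'Connell--Yor semi-discrete directed polymer when the number of lines, the time and the whole drift vector vary in an arbitrary way. When the fluctuations diverge, the limit laws are in bijection with the nonincreasing nonnegative sequences in the unit ball of $\ell^3$. They include the GUE Tracy--Widom, Baik--Ben Arous--P\'ech\'e and Gaussian laws. We give a necessary and sufficient condition for the Tracy--Widom limit, a Berry--Esseen bound of optimal order which is uniform in all parameters, and the order of the variance. For zero drifts at a fixed temperature, the exact rate of convergence to the Tracy--Widom law is $N^{-2/3}$.

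The proofs rest on an identity in law between the partition function and an exponential sum over the eigenvalues of an infinite GUE matrix with an external source.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The theorems are stated in Sections \ref{s:fe} and \ref{s:formula}. We first recall what is known about the model and say what is added here.

\subsection{Directed polymers in an inhomogeneous environment}
A directed polymer is a random path whose law is reweighted by the exponential of the energy that it collects in a random environment. The logarithm of the normalizing constant is the free energy. In $1+1$ dimensions it is predicted to fluctuate on the scale of the cube root of the length, with the GUE Tracy--Widom law \cite{KPZ,TW}. We study the exactly solvable model of O'Connell and Yor \cite{OY}, whose environment consists of $N$ Brownian motions on $[0,\tau]$ with drifts $a_1,\dots,a_N$.

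\subsubsection*{Perturbations of finite rank}
Borodin, Corwin and Ferrari \cite[Theorem 1.3]{BCF}, building on \cite{OC,BC}, treated $\tau=\kappa N$ with $\kappa$ fixed and a fixed number of nonzero drifts. They obtained the Tracy--Widom law for subcritical drifts and the laws of Baik, Ben Arous and P\'ech\'e \cite{BBP} in the critical window. For $\tau\asymp\sqrt N$ they obtained formulas for the KPZ equation with finitely many spikes. Later work added finitely many boundary sources \cite{BCFV,TV} and treated the log-gamma polymer with finitely many perturbed rows and columns \cite{BCD}. For the log-gamma polymer and models close to it, the temperature may also grow with the size \cite{KQ,Ran}. For zero drifts the limit is known as a process \cite{Vir}, and exponents and tail bounds are proved in \cite{SV,MSV,LS}. We know of no earlier result for this model that covers general drift vectors or gives a rate of convergence.

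\subsubsection*{Zero temperature}
At zero temperature the free energy is the largest eigenvalue of a GUE matrix with a source \cite{Bar,OC}, and more is known. Perturbations of growing rank and sufficient conditions for the Tracy--Widom limit are studied in \cite{Pec,ElK}, and finite size expansions in \cite{Cho,Bor}. Kernels with infinitely many parameters appear in \cite{Jo08}. Deformations of the Airy kernel by summable sequences were proposed in \cite{BP} and constructed in \cite{Dim}. For recent work on Dyson Brownian motion with infinitely many particles, see \cite{AL}.

\subsubsection*{Contributions of this paper}
We remove all assumptions on $N$, $\tau$ and $a$ from the theorem of \cite{BCF}. The outcome is organized like the theory of sums of independent random variables. It consists of a list of all limit laws, a Lindeberg-type criterion for the universal one, and a Berry--Esseen bound. The tool is a positive temperature version of the random matrix identity above. Our results concern the one-point distribution of this solvable model. We do not prove universality for general weights.

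\subsection{The free energy with arbitrary drifts}\label{s:fe}

\begin{definition}
Let $N\ge1$, $\tau>0$ and $a\in\R^N$. Let $B_1,\dots,B_N$ be independent standard Brownian motions, $B_m$ having drift $a_m$. With $s_0=0$ and $s_N=\tau$, the \emph{partition function} and the \emph{free energy} are
\[
\Zsd=\int_{0<s_1<\dots<s_{N-1}<\tau}\exp\Big(\sum_{m=1}^N \big(B_m(s_m)-B_m(s_{m-1})\big)\Big)ds_1\cdots ds_{N-1},\qquad \Fsd=\ln\Zsd .
\]
\end{definition}

\begin{definition}\label{d:par}
Let $\Psi=\Gamma'/\Gamma$ and $\zeta_k(y)=\sum_{l\ge0}(y+l)^{-k}$, so that $\Psi'=\zeta_2$. Let $\theta>\max_m a_m$ be the unique solution of $\sum_m\Psi'(\theta-a_m)=\tau$. Put $d_m=\theta-a_m$, $d_*=\min_m d_m$, and
\[
\mu=\tau\theta-\sum_{m=1}^N\Psi(d_m),\qquad \sigma^3=\sum_{m=1}^N\zeta_3(d_m),\qquad X=\frac{\Fsd-\mu+\gamma_{\rm E}}{\sigma},
\]
where $\gamma_{\rm E}$ is Euler's constant. The \emph{profile} $x=(x_1\ge x_2\ge\cdots)$ is the decreasing rearrangement of the numbers
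\[
\frac1{\sigma(d_m+k)},\qquad 1\le m\le N,\quad k\ge0 .
\]
Thus $\sum_jx_j^3=1$ and $x_1=1/(\sigma d_*)$.
\end{definition}

For $a=0$ and $\tau=\kappa N$, the numbers $\theta,\mu,\sigma$ are the $\theta^\kappa$, $Nf^\kappa$, $c^\kappa N^{1/3}$ of \cite{BCF}.

\begin{definition}\label{d:law}
Write $p_k=p_k(x)=\sum_jx_j^k$. Let $\X$ be the set of sequences $x_1\ge x_2\ge\dots\ge0$ with $p_3\le1$. It is compact under coordinatewise convergence. For $x\in\X$ put
\[
\Phi_x(z)=e^{(1-p_3)z^3/3}\prod_{j\ge1}\mathcal E(x_jz),\qquad \mathcal E(z)=(1+z)e^{-z+z^2/2},
\]
\begin{equation}\label{K}
K_x(u,v)=\frac1{(2\pi\I)^2}\int_{\mathcal C_w}dw\int_{\mathcal C_z}dz\,\frac{\Phi_x(z)}{\Phi_x(w)}\frac{e^{-zu+wv}}{z-w},\qquad F_x(r)=\det(1-K_x)_{L^2(r,\infty)} .
\end{equation}
The contour $\mathcal C_z$ is the boundary of $\{|\arg z|\le\pi/3,\ \Re z\ge1/2\}$, and $\mathcal C_w$ is the boundary of $\{|\arg(-w)|\le\pi/5,\ \Re w\le-1/2\}$. All unbounded contours are oriented upwards.
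\end{definition}

We show below that $K_x$ is the kernel of a determinantal point process $\lambda_1^x>\lambda_2^x>\cdots$, and that $F_x$ is the distribution function of $\lambda_1^x$. For $x=0$ these are the Airy process and the Tracy--Widom law $\FG$.

\begin{theorem}\label{t:A}
There are absolute constants $c,C,\sigma_0>0$ such that the following hold for all $N\ge1$, $\tau>0$ and $a\in\R^N$.
\begin{itemize}
\item[(a)] We have
\[
\sup_{r\in\R}|\PP(X\le r)-F_x(r)|\le C\sigma^{-2}.
\]
If $\sigma\ge\sigma_0$, the supremum is at least $c\sigma^{-2}$.
\item[(b)] We have
\[
\sup_{r\in\R}|\PP(X\le r)-\FG(r)|\le C\big(\sigma^{-2}+p_5(x)\big)\le \frac{2C}{(\sigma\min(1,d_*))^2}.
\]
\item[(c)] We have $c\,(\sigma^{3/2}+\sigma^2)\le\Var\Fsd\le C\,(\sigma^{3/2}+\sigma^2)$.
\end{itemize}
\end{theorem}

Two laws are of the same \emph{type} if they differ by an increasing affine map. Given a sequence of parameters $(N,\tau,a)$, we say that $\Fsd$ \emph{has a limit law} if $(\Fsd-\beta)/\alpha$ converges in distribution to a nondegenerate law, for some choice of sequences $\alpha>0$ and $\beta$. The index of the sequence is suppressed. Throughout, $\xi_1,\xi_2,\dots$ are independent exponential variables of mean one, independent of everything else.

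\begin{theorem}\label{t:B}
Consider an arbitrary sequence of parameters $(N,\tau,a)$.
\begin{itemize}
\item[(a)] Suppose $\sigma\to\infty$. Then $\Fsd$ has a limit law if and only if the profile converges to some $y\in\X$. In that case $X$ converges to $F_y$ in distribution and with all moments. Different $y$ give different types. Every $y\in\X$ occurs, even under the constraint $\tau=\kappa N$ with any fixed $\kappa>0$.
\item[(b)] If $\sigma\to s\in(0,\infty)$ and the profile converges to $y$, then $\Fsd-\mu$ converges to $\ln\sum_ie^{s\lambda_i^y}\xi_i$ in distribution and with all moments. A pair $(s,y)$ occurs if and only if the numbers $1/(sy_j)$ with $y_j\ne0$ form, with multiplicity, a possibly empty union of progressions $d+\Z_{\ge0}$.
\item[(c)] If $\sigma\to0$, then $(\Fsd-\ln\EE\Zsd)/\sqrt{\Var\Fsd}$ converges to the standard Gaussian law.
\item[(d)] $\Fsd$ has a limit law of the type of $\FG$ if and only if $\sigma\min(1,d_*)\to\infty$.
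\end{itemize}
\end{theorem}

Every sequence has a subsequence along which $\sigma$ and the profile converge. So (a)--(c) list all limit laws up to type.

\begin{corollary}\label{c:hom}
Let $a=0$.
\begin{itemize}
\item[(a)] For all $N$ and $\tau$,
\[
\sup_r|\PP(X\le r)-\FG(r)|\le C\min(N,\tau^2/N)^{-2/3}.
\]
The Tracy--Widom limit holds if and only if $N\to\infty$ and $\tau/\sqrt N\to\infty$.
\item[(b)] For $\tau=\kappa N$ with $\kappa>0$ fixed, as $N\to\infty$,
\[
\inf_{\alpha>0,\,\beta\in\R}\ \sup_r\big|\PP(\Fsd\le\alpha r+\beta)-\FG(r)\big|\asymp N^{-2/3}.
\]
\end{itemize}
\end{corollary}

\begin{remark}
Suppose $y$ has finitely many nonzero entries. If $p_3(y)<1$, then $\Phi_y$ is a real-rooted polynomial times the exponential of a cubic. An affine change of variables shows that $F_y$ is of the type of a law of \cite{BBP}. These are the limits found in \cite{BCF}. If $p_3(y)=1$, then $F_y$ is the law of the largest eigenvalue of a finite GUE matrix with a source, and it is Gaussian for $y=(1,0,\dots)$. This covers the supercritical regime. The natural condition on infinite sequences turns out to be cube summability, which is weaker than the summability assumed in \cite{BP,Dim}.
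\end{remark}

\begin{remark}
Let $\tau=\kappa N$. The lines with $\Psi'(d_m)\ge\kappa/2$ account for at least half of $\tau$, and they satisfy $\zeta_3(d_m)\ge c_\kappa\Psi'(d_m)$. Hence $\sigma^3\ge c_\kappa\tau/2$, and the error in Theorem~\ref{t:A}(a) is $O(N^{-2/3})$ uniformly over $a\in\R^N$. If the largest drift has multiplicity $k$, then $x_1\le k^{-1/3}$. So $k\to\infty$ forces the Tracy--Widom limit, whatever the other drifts are.
\end{remark}

The shift by $\gamma_{\rm E}$ in the definition of $X$ is the one found for the KPZ equation in \cite{SS}; see also \cite{FF}.

\subsection{A random matrix formula for the partition function}\label{s:formula}

\begin{theorem}\label{t:C}
For all $N\ge1$, $\tau>0$ and $a\in\R^N$,
\[
\Zsd\overset{d}{=}e^{\mu}\sum_{i\ge1}e^{\sigma\lambda_i^x}\,\xi_i .
\]
Equivalently, $\EE\, e^{-u\Zsd}=\EE\prod_i(1+ue^{\mu+\sigma\lambda^x_i})^{-1}$ for $u>0$.
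\end{theorem}

Up to a shift, the points $\sigma\lambda_i^x$ are the top of the spectrum of a GUE matrix whose source has the infinitely many eigenvalues $a_m-k$, $k\ge0$. For $N=1$ this is the process of \cite{Jo04,Ahn}.

For the KPZ equation, the analogous identity with the Airy process is due to Borodin and Gorin \cite{BG}, based on \cite{ACQ}; its form as a random sum is in \cite{GS}. Related matchings for discrete models are in \cite{Bo18,IMS}. For the present model, Imamura and Sasamoto \cite{IS} and Cafasso and Claeys \cite{CC} wrote the Laplace transform as a multiplicative statistic of a \emph{signed} measure on $N$ points. We pass from their $N\times N$ determinant to a probability measure on infinitely many points. Positivity is used throughout: it gives monotonicity, log-concavity and the FKG inequality. For the use of log-concavity at the spectral edge, see \cite{BK}.

\section{Free energy fluctuations from the random matrix formula}\label{s:red}

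In this section we reduce the results of Section~\ref{s:fe} to Theorem~\ref{t:C} and three propositions, which are proved in Sections \ref{s:A} and \ref{s:B}. The lower bound in Corollary~\ref{c:hom}(b) is proved in Section~\ref{s:sharp}. Standard facts are collected in the Appendix. Constants $c,C>0$ are absolute unless we say otherwise.

We write $\e=1/\sigma$, $\lambda_i=\lambda_i^x$, $L=L_x=\lambda_1^x$, and
\[
Y_s=\sum_ie^{s\lambda_i},\qquad m_x(s)=\EE Y_s .
\]
By Proposition~\ref{p:proc} below, the law of $\lambda^x$, the law of $\sum_ie^{s\lambda_i}\xi_i$ and the finite number $m_x(s)$ depend continuously on $(s,x)\in(0,\infty)\times\X$.

\begin{proposition}\label{p:unif}
The following hold uniformly in $x\in\X$.
\begin{itemize}
\item[(a)] $F_x(-R)+1-F_x(R)\le Ce^{-cR}$ for $R\ge0$.
\item[(b)] $|F_x''(r)|\le C$ for $r\in\R$.
\item[(c)] $\EE\sum_{i\ge2}e^{-(\lambda_1-\lambda_i)/\e}\le C\e^2$ for $0<\e\le c$.
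\item[(d)] $\sup_r|F_x(r)-\FG(r)|\le Cp_5(x)$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{p:types}
\textup{(a)} If $F_x$ and $F_{x'}$ are of the same type, then $x=x'$.
\textup{(b)} For $s>0$ and $x\in\X$, the law of $\ln\sum_ie^{s\lambda_i}\xi_i$ is not of the type of $\FG$.
\end{proposition}

\begin{proposition}\label{p:weak}
If $\sigma\to0$, then $\Var\Fsd\asymp\sigma^{3/2}$ and the conclusion of Theorem~\ref{t:B}(c) holds.
\end{proposition}

\subsection{Critical point calculation}
The known formulas for the polymer are built from the function
\[
W(z)=e^{\tau z^2/2}\prod_{m=1}^N\frac1{\Gamma(z-a_m)} .
\]
By Definition~\ref{d:par}, $(\ln W)'(\theta)=\mu$ and $(\ln W)''(\theta)=0$. Moreover, $(\ln W)'''(z)=2\sum_{m,k}(z-a_m+k)^{-3}$, while $(\ln\mathcal E)'''(z)=2(1+z)^{-3}$. Integrating three times gives the exact identity
\begin{equation}\label{WPhi}
W(\theta+z/\sigma)=W(\theta)\,e^{\mu z/\sigma}\,\Phi_x(z).
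\end{equation}
The usual steepest descent argument replaces $\Phi_x(z)$ by $e^{z^3/3}$. We keep the whole function, and use the fact that it ranges over a compact family.

\subsection{Proof of Theorem~\ref{t:A}(a) and (b)}
We may assume that $\sigma$ is large. By Theorem~\ref{t:C} we may take
\[
X=L+\e\big(\ln(\xi_1+S)+\gamma_{\rm E}\big),\qquad S=\sum_{i\ge2}e^{-(\lambda_1-\lambda_i)/\e}\xi_i .
\]
Proposition~\ref{p:unif}(c) gives $\EE S\le C\e^2$. The variable $\chi=\ln\xi_1+\gamma_{\rm E}$ has mean $0$ and variance $\pi^2/6$.

Condition on everything except $\xi_1$. The total variation distance between $\xi_1+S$ and $\xi_1$ is then $1-e^{-S}\le S$. Hence
\[
|\PP(X\le r)-\EE F_x(r-\e\chi)|\le C\e^2 .
\]
By Proposition~\ref{p:unif}(b) and Taylor's formula, $|\EE F_x(r-\e\chi)-F_x(r)|\le C\e^2$. This is the upper bound in (a). Part (b) follows from Proposition~\ref{p:unif}(d) and $p_5\le x_1^2$.

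For the lower bound, note that
\[
\EE|X-L-\e\chi|=\e\,\EE\ln(1+S/\xi_1)\le C\e\,\EE(S/\xi_1)^{3/4}\le C\e^{5/2}.
\]
So for each $h\in C_c^\infty(\R)$,
\begin{equation}\label{weak}
\EE h(X)-\EE h(L_x)=\frac{\pi^2}{12}\e^2\,\EE h''(L_x)+O_h(\e^{5/2}).
\end{equation}
The left side is at most $\|h'\|_{L^1}$ times the supremum in (a). For each $x$ there is an $h$ with $\EE h''(L_x)\ne0$. By continuity and compactness, there is a finite family of functions $h$ with $\max_h|\EE h''(L_x)|\ge c$ for all $x\in\X$. The lower bound follows. \qed

\subsection{Proof of Theorem~\ref{t:B}, Theorem~\ref{t:A}(c) and Corollary~\ref{c:hom}(a)}
Suppose that $\sigma$ is bounded away from $0$. Put $X'=(\Fsd-\mu)/\sigma$ and $t=\min(1,\sigma)$. Theorem~\ref{t:C} and the subadditivity of $y\mapsto y^{t/\sigma}$ give
\[
X'\ge L+\e\ln\xi_1,\qquad \EE e^{tX'}\le m_x(t).
\]
With Proposition~\ref{p:unif}(a), $X'$ has uniformly exponential tails. So convergence in distribution implies convergence of all moments.

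The convergence in Theorem~\ref{t:B}(a) follows from Theorem~\ref{t:A}(a), and that in (b) from Theorem~\ref{t:C}. Part (c) is Proposition~\ref{p:weak}. If $\sigma\to\infty$ and $\Fsd$ has a limit law, then by convergence of types all limit points of the profile give laws of one type. By Proposition~\ref{p:types}(a) there is only one limit point, so the profile converges.

Next we realize the limits in (a). Let $y$ have $n<\infty$ nonzero entries and $p_3(y)<1$. Let $\Psi'(\theta^\kappa)=\kappa$, and put
\[
s_N^3=\frac{N\zeta_3(\theta^\kappa)}{1-p_3(y)},\qquad d_m=\frac1{s_Ny_m}\quad(m\le n).
\]
Define $\theta$ by $(N-n)\Psi'(\theta)=\kappa N-\sum_{m\le n}\Psi'(d_m)$. Take $a_m=\theta-d_m$ for $m\le n$ and $a_m=0$ otherwise. The last sum is $O(N^{2/3})$, so $\theta\to\theta^\kappa$. Thus $\sigma\sim s_N$ and the profile tends to $y$. Such $y$ are dense in $\X$, and a diagonal argument gives all of $\X$.

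In (b), order the $d_m$ increasingly, with $d_m=\infty$ for $m>N$. Then $d_m\ge m^{1/3}/\sigma$. Along a subsequence each $d_m$ converges in $(0,\infty]$, and $y$ has the stated form. Conversely, given $(s,y)$ of this form, keep the first $n$ progressions. If necessary, add $M$ more with a common starting point chosen to make $\sigma=s$. Take $a_m=-d_m$ and $\tau=\sum_m\Psi'(d_m)$, and let $M$ and $n$ tend to infinity.

Sufficiency in (d) is Theorem~\ref{t:A}(b). For necessity, take any subsequence along which $\sigma\to s\in[0,\infty]$ and the profile tends to $y$. Part (c) excludes $s=0$, and Proposition~\ref{p:types}(b) excludes $0<s<\infty$. Then Proposition~\ref{p:types}(a) gives $y=0$, that is, $\sigma d_*\to\infty$.

If Theorem~\ref{t:A}(c) failed, the ratio $\Var\Fsd/(\sigma^{3/2}+\sigma^2)$ would tend to $0$ or $\infty$ along a sequence on which $\sigma$ and the profile converge. The limits in (a) and (b) are nondegenerate, so this contradicts the convergence of moments or Proposition~\ref{p:weak}.

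Finally let $a=0$. Since $\zeta_k(\theta)\asymp\theta^{-k}+\theta^{1-k}$ for $k=2,3$, we get $(\sigma\min(1,\theta))^3\asymp\min(N,\tau^2/N)$. This gives Corollary~\ref{c:hom}(a) and the upper bound in Corollary~\ref{c:hom}(b). \qed

\section{Proof of Theorem~\ref{t:C}: the main formula}

\subsection{Contour estimates}
For a probability measure $\nu$ on $[0,1]$ and $z\notin(-\infty,-1]$ put
\[
U(z)=z^2\int\frac{\nu(dt)}{1+tz},\qquad \Phi(z)=\exp\int_0^zU .
\]
Since $(\ln\mathcal E)'(z)=z^2/(1+z)$, the measure $\nu_x=(1-p_3)\delta_0+\sum_jx_j^3\delta_{x_j}$ gives $\Phi=\Phi_x$. For $z=\rho e^{\I\varphi}$,
\begin{equation}\label{der}
\begin{aligned}
\partial_\rho\ln|\Phi(z)|&=\rho^2\int\frac{\cos3\varphi+t\rho\cos2\varphi}{|1+tz|^2}\,\nu(dt),\\
\Re U(z)&=\rho^2\int\frac{\cos2\varphi+t\rho\cos\varphi}{|1+tz|^2}\,\nu(dt).
\end{aligned}
\end{equation}
Let $\mathcal V$ be the union of the two rays from $0$ with angles $\pm2\pi/3$.

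\begin{lemma}\label{l:cont}
The following hold uniformly in $\nu$.
\begin{itemize}
\item[(a)] $|\Phi(z)|\le Ce^{-c|z|^2}$ on $\mathcal C_z$, and $|\Phi(w)|^{-1}\le Ce^{-c|w|^2}$ on $\mathcal C_w$.
\item[(b)] $|\Phi(z)|\le\Phi(\Re z)$ for $\Re z\ge0$.
\item[(c)] For $w\in\mathcal V$ and $s>0$, $|\Phi(w+s)/\Phi(w)|\le\Phi((s+\Re w)_+)$. If $|w|\ge4s$, then
\[
\Big|\frac{\Phi(w+s)}{\Phi(w)}\Big|\le\exp\Big(-cs|w|^2\int\frac{\nu(dt)}{1+t|w|}\Big)\le\exp\Big(-\frac{cs|w|^2}{1+|w|}\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Both $\cos3\varphi$ and $\cos2\varphi$ are negative at $\varphi=\pi/3$ and positive at $\varphi=4\pi/5$. On these rays the first expression in \eqref{der} therefore has the required sign, and its modulus is at least $c\rho^2/(1+\rho)$. This gives (a).

For $t>0$ we have $z^2/(1+tz)=z/t-t^{-2}+t^{-2}(1+tz)^{-1}$. It follows that $\Re U(z)\le U(\Re z)$ for $\Re z\ge0$. By \eqref{der}, $|\Phi|\le1$ on the imaginary axis, and $\Re U\le0$ for $\pi/2\le|\varphi|\le2\pi/3$. Integrating $\Re U$ along horizontal segments gives (b) and the first claim of (c).

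If $|w|\ge4s$, every point of the segment $[w,w+s]$ has $|w|/2\le\rho\le|w|$, $\cos\varphi\le-1/4$ and $\cos2\varphi\le-1/2$. The second line of \eqref{der} now gives the rest of (c).
\end{proof}

For $r\in\C$ define an operator on $L^2(0,\infty)$ by
\begin{equation}\label{Kr}
K_x^r=\frac1{(2\pi\I)^2}\int_{\mathcal C_w}dw\int_{\mathcal C_z}dz\,\frac{\Phi_x(z)}{\Phi_x(w)}\frac{e^{-r(z-w)}}{z-w}\,e_z\otimes e_{-w},\qquad e_z(u)=e^{-zu}.
\end{equation}
For real $r$ this is a translate of $K_x$ on $L^2(r,\infty)$. On the contours, $|z-w|\ge1$ and $\|e_z\|,\|e_{-w}\|\le1$. So the trace norm is at most the integral of the modulus of the scalar factor. By Lemma~\ref{l:cont}(a),
\begin{equation}\label{tn}
\|K_x^r\|_1\le Ce^{C|r|^2}\quad(r\in\C),\qquad \|K_x^r\|_1\le C\quad\text{if }\operatorname{dist}(r,[0,\infty))\le2 .
\end{equation}
We have $\mathcal E(x_jz)e^{-x_j^3z^3/3}=1+O(x_j^4)$ locally uniformly in $z$, and $x_j\le j^{-1/3}$. Hence $\Phi_x(z)$ is jointly continuous in $(x,z)$. Therefore $K_x^r$ is jointly continuous in trace norm, and $F_x(r)$ is jointly continuous and entire in $r$.

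For now we \emph{define}
\begin{equation}\label{m}
m_x(s)=\frac1{2\pi\I s}\int_{\mathcal V}\frac{\Phi_x(w+s)}{\Phi_x(w)}\,dw,\qquad s>0 .
\end{equation}
By Lemma~\ref{l:cont}(c) it is jointly continuous. A Gaussian integral gives $m_0(s)=e^{s^3/12}/(2\sqrt\pi s^{3/2})$.

\begin{lemma}\label{l:res}
Fix $x\ne0$ and write $\Phi=\Phi_x$. Let $-b_1>-b_2>\cdots$ be the distinct zeros of $\Phi$, with multiplicities $k_j$. Put $Q_j(s)=\Res_{w=-b_j}\Phi(w+s)/\Phi(w)$. There are constants $c_j\neq0$ such that
\begin{equation}\label{Q}
Q_j(s)=c_j\,\Phi(s-b_j)\,U(s)^{k_j-1}\big(1+O(1/|s|)\big),\qquad s\to\infty,\quad|\arg s|\le2\pi/3 .
\end{equation}
For fixed $B>0$ different from all $b_j$, as $s\to+\infty$,
\begin{equation}\label{mexp}
s\,m_x(s)=\sum_{b_j<B}Q_j(s)+O\big(s\,\Phi(s-B)\big).
\end{equation}
Also, for fixed $b$, $\ln\Phi(s-b)=\ln\Phi(s)-(b+o(1))U(s)$, and $s/2\le U(s)\le s^2$ for $s\ge1$. In particular $m_x\not\equiv0$.
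\end{lemma}

\begin{proof}
For $|\arg z|\le3\pi/4$, the numbers $1/(1+tz)$ lie in a sector of opening $3\pi/4$ and have modulus $\asymp1/(1+t|z|)$. Hence $|U(z)|\asymp U(|z|)$. Cauchy's estimate gives $U^{(l)}(z)=O(|U(z)|/|z|^l)$ in any smaller sector. There $\Phi^{(l)}/\Phi=U^l(1+O(1/|z|))$ and $U(z-b)=U(z)(1+O(1/|z|))$. The residue $Q_j$ is a linear combination of $\Phi^{(l)}(s-b_j)$, $l<k_j$, with nonzero top coefficient. This proves \eqref{Q} and the statements about $\ln\Phi$ and $U$.

Replace the part of $\mathcal V$ in $\Re w>-B$ by a vertical segment on $\Re w=-B$. This collects the residues in \eqref{mexp}. By Lemma~\ref{l:cont}(b,c), the new integrand is $O(\Phi(s-B))$ for $|w|\le4s$, and the rest of the contour contributes $O(1)$.
\end{proof}

\subsection{The point processes}
Let $\X_0$ be the set of $x\in\X$ with finitely many nonzero entries and $p_3=1$. It is dense in $\X$: truncate a given sequence and append many equal small entries. For $x\in\X_0$ with $M$ nonzero entries put $z_j=-1/x_j$ and
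\[
H_x=\sqrt{p_2}\,G+p_2\diag(z_1,\dots,z_M)-p_1 ,
\]
where $G$ is an $M\times M$ Hermitian matrix with density proportional to $e^{-\tr G^2/2}$. Let $\lambda^x$ be its ordered eigenvalues, followed by $-\infty,-\infty,\dots$.

We recall the classical formulas for this ensemble \cite{BH}. Here $\Phi_x(z)=e^{p_2z^2/2-p_1z}\prod_j(1-z/z_j)$. Suppose the $z_j$ are distinct, and define $\psi_k$ by
\begin{equation}\label{psi}
\int_\R e^{z\lambda}\psi_k(\lambda)\,d\lambda=\frac{\Phi_x(z)}{(z-z_k)\Phi_x'(z_k)} .
\end{equation}
The $\psi_k$ span the polynomials of degree less than $M$ multiplied by $e^{-(\lambda+p_1)^2/2p_2}$, and they are biorthogonal to the functions $e^{z_j\lambda}$. By the Harish-Chandra--Itzykson--Zuber formula, the ordered eigenvalues have density $\det[e^{z_j\lambda_i}]\det[\psi_k(\lambda_i)]$. Hence
\begin{equation}\label{andr}
\EE\prod_{i\le M}h(\lambda_i)=\det\Big[\int h(\lambda)e^{z_j\lambda}\psi_k(\lambda)\,d\lambda\Big]_{j,k=1}^M
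\end{equation}
for bounded $h$. The eigenvalues are determinantal with kernel $\sum_k\psi_k(u)e^{z_kv}$. Taking residues in $w$ and deforming $\mathcal C_z$ to a vertical line shows that this kernel is \eqref{K}. Likewise $\EE Y_s=\sum_k\Phi_x(z_k+s)/(s\Phi_x'(z_k))$, which is \eqref{m}. These last two facts extend to coinciding $z_j$ by continuity.

\begin{proposition}\label{p:proc}
For each $x\in\X$ there is a nonincreasing random sequence $\lambda^x$ in $[-\infty,\infty)$ whose finite terms form a determinantal process with kernel $K_x$. We have $\PP(\lambda_1\le r)=F_x(r)$ and $\EE Y_s=m_x(s)$. The laws of $\lambda^x$ and of $\sum_ie^{s\lambda_i}\xi_i$ are continuous in $(s,x)$.
\end{proposition}

\begin{proof}
Let $x^{(n)}\in\X_0$ tend to $x$. The kernels converge locally uniformly, and in trace norm on every half-line $(r,\infty)$. The joint generating function of the numbers of points in finitely many intervals bounded below is a Fredholm determinant. So these numbers converge in distribution and with all moments. Thus $\lambda^{x^{(n)}}$ converges coordinatewise in distribution to a process with kernel $K_x$.

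For each $n$, the part of $m_{x^{(n)}}(s)=\int e^{su}K_{x^{(n)}}(u,u)\,du$ coming from $|u|>R$ is at most $e^{-sR/2}(m_{x^{(n)}}(s/2)+m_{x^{(n)}}(3s/2))$. Hence $\EE Y_s=m_x(s)$ in the limit.

The convergence argument now applies to any convergent sequence in $\X$. Finally, $ie^{s\lambda_i/2}\le Y_{s/2}$ gives $\sum_{i>M}e^{s\lambda_i}\le Y_{s/2}^2/M$. So the tails of the series are uniformly small in probability, and the last claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t:C}}
Both laws in the theorem are continuous in $a$. So we may assume that $a_j-a_k\notin\Z$ for $j\ne k$. For an entire function $\phi$ with simple zeros at the $a_k$ and Gaussian decay on vertical lines, and for $u>0$, put
\[
\mathcal D[\phi](u)=\det\left[\frac1{2\pi\I}\int_{-1/2+\I\R}\frac{\pi u^s}{\sin(-\pi s)}\,\frac{\phi(a_j+s)\,ds}{(a_j+s-a_k)\,\phi'(a_k)}\right]_{j,k=1}^N .
\]

\subsubsection*{Step 1: the polymer}
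We use the formula of Borodin and Corwin \cite[Section 5.2]{BC}, referred to in \cite{BCF} as Theorem 5.2.10 of that paper. Let $\mathcal C$ be a small positively oriented circle around $0$, with measure $dv/2\pi\I$. For drifts close enough to $0$ it states that $\EE e^{-u\Zsd}=\det(1+K_u)_{L^2(\mathcal C)}$, where
\[
K_u(v,v')=\frac1{2\pi\I}\int_{1/2+\I\R}\frac{\pi u^s}{\sin(-\pi s)}\,\frac{W(v+s)}{W(v)}\,\frac{ds}{v+s-v'} .
\]
Inside $\mathcal C$ the kernel is analytic in $v'$ and has simple poles in $v$ at the $a_j$. Taking residues in the Fredholm series and conjugating by $\diag(W'(a_j))$ gives $\det(1+A)$. Here $A$ is the matrix in $\mathcal D[W]$, with the contour $1/2+\I\R$ in place of $-1/2+\I\R$. Moving the contour back crosses only the pole $s=0$, whose residue is $-\delta_{jk}$. Therefore
\begin{equation}\label{NN}
\EE e^{-u\Zsd}=\mathcal D[W](u).
\end{equation}
This is the determinant of \cite{IS,CC}. The left side is entire in $a$ by the Cameron--Martin formula. The right side is holomorphic on the connected set $\{a\in\C^N:a_j-a_k\notin\Z\text{ for }j\ne k\}$. So \eqref{NN} holds for all the drifts under consideration.

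\subsubsection*{Step 2: a finite matrix}
Adding a constant to all drifts shifts $\Fsd$ and $\mu$ by the same amount, and changes neither $\sigma$ nor $x$. So assume $\theta=0$, that is, $a_m=-d_m$. Put
\[
\phi_n(z)=\prod_{m=1}^N\prod_{k=0}^{n-1}\mathcal E\Big(\frac z{d_m+k}\Big),\qquad \phi(z)=\Phi_x(\sigma z).
\]
Then $\phi_n(z)=\Phi_{x^{(n)}}(\sigma_nz)$ with $x^{(n)}\in\X_0$, $x^{(n)}\to x$ and $\sigma_n\to\sigma$. The eigenvalues $\ell_i$ of $\sigma_nH_{x^{(n)}}$ satisfy \eqref{psi} and \eqref{andr} with $\phi_n$ in place of $\Phi_x$. The zeros of $\phi_n$ are the distinct numbers $a_m-k$.

Apply \eqref{andr} with $h(\lambda)=1/(1+ue^\lambda)$, indexing rows and columns by the pairs $(m,k)$. We have
\[
h(\lambda)e^{(a_m-k)\lambda}+u\,h(\lambda)e^{(a_m-k+1)\lambda}=e^{(a_m-k)\lambda}.
\]
For $k=n-1,\dots,1$ in turn, add $u$ times row $(m,k-1)$ to row $(m,k)$. By biorthogonality, row $(m,k)$ becomes the corresponding row of the identity matrix. So the determinant equals its $N\times N$ minor with $k=0$. Now insert
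\[
\frac1{1+y}=\frac1{2\pi\I}\int_{-1/2+\I\R}\frac{\pi y^s\,ds}{\sin(-\pi s)},\qquad y=ue^\lambda,
\]
and use \eqref{psi}. This gives
\begin{equation}\label{fin}
\EE\exp\Big(-u\sum_ie^{\ell_i}\xi_i\Big)=\EE\prod_i\frac1{1+ue^{\ell_i}}=\mathcal D[\phi_n](u).
\end{equation}

\subsubsection*{Step 3: the limit}
Fix $v\in\R$. If $t|v|\le1/2$, then for $y\in\R$,
\[
|\mathcal E(t(v+\I y))|^2\le\mathcal E(tv)^2\exp\big(t^2y^2((1+tv)^{-2}-1)\big)\le\mathcal E(tv)^2e^{C|v|t^3y^2}.
\]
Each of the finitely many remaining factors of $\phi_n$ is a linear function times a Gaussian in $y$. Since $\sum_{m,k}(d_m+k)^{-3}<\infty$, the functions $\phi_n(v+\I y)$ have Gaussian decay in $y$, uniformly in $n$. Hence $\mathcal D[\phi_n](u)\to\mathcal D[\phi](u)$.

By \eqref{WPhi}, $W(z)=W(0)e^{\mu z}\phi(z)$. A diagonal conjugation gives $\mathcal D[\phi](u)=\mathcal D[W](ue^{-\mu})$. By Proposition~\ref{p:proc}, the left side of \eqref{fin} tends to the Laplace transform of $\sum_ie^{\sigma\lambda_i^x}\xi_i$. Comparing with \eqref{NN} proves the theorem. \qed

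\section{Details in the proof of Theorem~\ref{t:A} and Corollary~\ref{c:hom}}\label{s:A}

\subsection{Proof of Proposition~\ref{p:unif}(a)}
Let $x\in\X_0$. Let $\lambda^{(k)}$ be the spectrum of the top left $k\times k$ corner of $H_x$, let $|\lambda^{(k)}|$ be its sum, and let $\lambda=\lambda^{(M)}$. For the GUE, the corners are uniform on interlacing arrays given $\lambda$ \cite{Bar}. The source tilts the law by $\exp(\sum_kz_k(H_x)_{kk})$. So the array has density proportional to
\begin{equation}\label{GT}
\prod_{i<j}(\lambda_i-\lambda_j)\prod_ie^{-(\lambda_i+p_1)^2/2p_2}\prod_ke^{z_k(|\lambda^{(k)}|-|\lambda^{(k-1)}|)}\ \mathbf 1_{\rm interlacing}.
\end{equation}
It is log-concave. By (A1), $F_x$ is log-concave for $x\in\X_0$, and hence for all $x\in\X$.

The upper tail follows from $1-F_x(r)\le m_x(1)e^{-r}$. Since $m_x\not\equiv0$, no $F_x$ is identically $1$. So the increasing open sets $\{x:F_x(-n)<1-1/n\}$ cover $\X$, and one of them equals $\X$. Fix this $n$, and choose $r_1$ with $F_x(r_1)\ge1-1/(2n)$ for all $x$. The concave function $\ln F_x$ increases by at least $c$ between $-n$ and $r_1$. This gives the lower tail. In particular $\lambda_1$ is almost surely finite. \qed

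\subsection{Proof of Proposition~\ref{p:unif}(b)}
For $r\ge-1$ the claim follows from \eqref{tn} and Cauchy's estimate. For the left tail we first show that
\begin{equation}\label{order}
|F_x(r)|\le e^{CR^5}\qquad\text{for }r\in\C,\quad|r|\le R,\quad R\ge1 .
\end{equation}
Put $q=\frac{(z-1)(w+1)}{(z+1)(w-1)}$. On the contours $|q|\le e^{-c/|z|}$, and
\[
\frac1{z-w}=\frac{-2}{(z+1)(w-1)}\sum_{k<n}q^k+\frac{q^n}{z-w}.
\]
Inserted in \eqref{Kr}, the finite sum gives an operator of rank at most $n$. So the $(n+1)$st singular value of $K_x^r$ is at most
\[
C\iint e^{-c|z|^2-c|w|^2+R|z|+R|w|-cn/|z|}\,|dz|\,|dw|\le Ce^{CR^2-cn^{2/3}} .
\]
Weyl's inequality bounds $|\det(1-K_x^r)|$ by the product of $1$ plus the singular values, and \eqref{order} follows.

Now let $r=-R\le-1$. Let $P$ be the Taylor polynomial of $F_x$ at $r$ of degree $D=\lceil C'R^5\rceil$. Apply \eqref{order} on the disc of radius $2$ around $r$. For $C'$ large it gives $|F_x-P|\le e^{-R}$ on $[r-1,r+1]$. By part (a), $|P|\le Ce^{-cR}$ on this interval. Markov's inequality for polynomials gives
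\[
|F_x''(r)|=|P''(r)|\le CD^4e^{-cR}\le C. \qed
\]

\subsection{Proof of Proposition~\ref{p:unif}(c)}
By Fatou's lemma it suffices to treat $x\in\X_0$. Put $h_i=\lambda_1-\lambda_i$. For every $x\in\X$ the process has no multiple points and $\lambda_1$ is finite, so $h_2>0$ almost surely. By continuity and compactness, there is an absolute $\delta>0$ with $\PP(h_2\ge2\delta)\ge1/2$ for all $x$.

Fix $2\le i\le M$. The function \eqref{GT} remains log-concave after division by $\lambda_1-\lambda_i$. By (A1), $h_i$ therefore has a density $h\,k(h)$ on $(0,\infty)$ with $k$ log-concave.

Put $A=\delta^{-1}\ln5$. Suppose the right derivative of $\ln k$ at $\delta$ were at most $-A$. Then $k(h+\delta)\le k(h)/5$ for $h\ge\delta$, and so
\[
\PP(h_i\ge2\delta)=\int_\delta^\infty(h+\delta)k(h+\delta)\,dh\le\frac25 .
\]
This is impossible because $h_i\ge h_2$. Hence $e^{Ah}k(h)$ increases on $(0,\delta]$, and
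\[
\sup_{(0,\delta/2]}k\le5\inf_{[\delta/2,\delta]}k\le C\,\PP(h_i\le\delta).
\]
By part (a), fix $s\in(0,1]$ with $\EE e^{-s\lambda_1}\le C$ for all $x$. For $\e\le1/2$, splitting at $h_i=\delta/2$ gives
\[
\EE e^{-h_i/\e}\le C\e^2\,\PP(h_i\le\delta)+e^{-\delta/4\e}\,\EE e^{-sh_i}\le C\e^2\,\EE e^{-sh_i}.
\]
The sum over $i$ is thus at most $C\e^2\,\EE[e^{-s\lambda_1}Y_s]$.

The density \eqref{GT} is a product of functions of one coordinate and of log-concave functions of a difference of two coordinates. Also $e^{-s\lambda_1}$ is decreasing and $Y_s$ is increasing. The FKG inequality (A2) gives
\[
\EE[e^{-s\lambda_1}Y_s]\le\EE e^{-s\lambda_1}\,m_x(s)\le C. \qed
\]

\subsection{Proof of Proposition~\ref{p:unif}(d)}\label{s:pert}
Let $g(z)=\ln\Phi_x(z)-z^3/3$. We have $p_k=\int t^{k-3}\nu_x(dt)$ for $k\ge4$, so $p_4^2\le p_5$, and
\begin{equation}\label{g}
g'(z)=-z^3\int\frac{t\,\nu_x(dt)}{1+tz}=-p_4z^3+z^4\int\frac{t^2\,\nu_x(dt)}{1+tz}.
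\end{equation}
On the segments from $0$ to points of $\mathcal C_z\cup\mathcal C_w$ we have $|1+tz|\ge1/2$. So on the contours
\[
|g(z)|\le Cp_4|z|^4,\qquad |g(z)+p_4z^4/4|\le Cp_5|z|^5 .
\]
For a polynomial $P(z,w)$, let $K[P]$ be the operator \eqref{Kr} with $x=0$ and with the factor $P$ inserted. Put $\Delta=g(z)-g(w)$ and use
\[
e^\Delta=1+\Delta+\Delta^2\int_0^1(1-\vartheta)e^{\vartheta\Delta}\,d\vartheta .
\]
The function $e^{z^3/3+\vartheta g(z)}$ is the $\Phi$ of the measure $(1-\vartheta)\delta_0+\vartheta\nu_x$, so Lemma~\ref{l:cont}(a) applies to it. With $r_-=\max(-r,0)$ and $K'=K[(w^4-z^4)/4]$, we obtain
\[
\|K_x^r-K_0^r-p_4K'\|_1\le Cp_5e^{Cr_-^2},\qquad \|K'\|_1\le Ce^{Cr_-^2}.
\]
The substitution $(z,w)\mapsto(-w,-z)$, followed by a deformation of contours, shows that $K'$ is antisymmetric. The resolvent $\mathcal R=(1-K_0^r)^{-1}$ is symmetric. Hence $\tr(\mathcal RK')=0$.

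By (B3), the operator $T=\mathcal R(K_x^r-K_0^r)$ satisfies
\[
\|T\|_1^2+|\tr T|\le Cp_5e^{Cr_-^2}.
\]
We have $F_x(r)=\FG(r)\det(1-T)$ and $|\det(1-T)-1+\tr T|\le\|T\|_1^2e^{\|T\|_1}$. So there is an absolute $C_1$ such that
\[
|F_x(r)-\FG(r)|\le C_1p_5e^{C_1r_-^2}\,\FG(r)\qquad\text{whenever }C_1p_5e^{C_1r_-^2}\le1 .
\]
We may assume $0<C_1p_5<1$. Define $R>0$ by $C_1p_5e^{C_1R^2}=1$. For $r\ge-R$ the claim follows from (B2). For $r\le-R$, both distribution functions are at most
\[
2\FG(-R)\le Ce^{-R^3/12}\le Ce^{-C_1R^2}\le Cp_5. \qed
\]

\subsection{The lower bound in Corollary~\ref{c:hom}(b)}\label{s:sharp}
Here $\theta$ is fixed, constants may depend on it, and $\e\asymp N^{-1/3}$. We have $p_k=\alpha_k\e^{k-3}$ with $\alpha_k=\zeta_k(\theta)/\zeta_3(\theta)$. Expanding \eqref{g} and $e^\Delta$ one order further gives, in trace norm and locally uniformly in $r$,
\[
K_x^r=K_0^r+\e K[P_1]+\e^2K[P_2]+O(\e^3),
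\]
where
\[
P_1=\frac{\alpha_4}4(w^4-z^4),\qquad P_2=\frac{\alpha_5}5(z^5-w^5)+\frac{P_1^2}2 .
\]
Since $\tr(\mathcal RK[P_1])=0$, it follows that $F_x=\FG+\e^2J+O(\e^3)$, with
\[
J=-\FG\cdot\Big(\tr(\mathcal RK[P_2])+\tfrac12\tr\big((\mathcal RK[P_1])^2\big)\Big).
\]

To find $J(r)$ as $r\to+\infty$, use the contours $z=\sqrt r+\I y_1r^{-1/4}$ and $w=-\sqrt r+\I y_2r^{-1/4}$. On them the exponential factor in \eqref{Kr} has modulus $\exp(-\frac43r^{3/2}-y_1^2-y_2^2)$, and its phase tends to $0$ pointwise. So $\|K[P]\|_1\le r^Ce^{-4r^{3/2}/3}$ for fixed $P$ and large $r$, and products of two such operators are negligible. Moreover,
\[
r^{-5/2}P_2\to\tfrac25\alpha_5-\tfrac12\alpha_4^2(y_1+y_2)^2 ,
\]
with a polynomial bound in $y_1,y_2$. The mean of $(y_1+y_2)^2$ under the weight $e^{-y_1^2-y_2^2}$ is $1$. Dominated convergence gives
\begin{equation}\label{J}
J(r)=\big(\tfrac12\alpha_4^2-\tfrac25\alpha_5+o(1)\big)\,r^{5/2}\,(1-\FG(r)).
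\end{equation}
The constant here is positive. Indeed,
\[
(k-1)\zeta_k(\theta)=\frac1{\Gamma(k-1)}\int_0^\infty t^{k-2}\,\frac{te^{-\theta t}}{1-e^{-t}}\,dt,
\]
and $t/(1-e^{-t})=(\int_0^1e^{-ut}du)^{-1}$ is log-concave. So (A4) gives $8\zeta_3\zeta_5\le9\zeta_4^2$, that is, $\alpha_5\le\frac98\alpha_4^2<\frac54\alpha_4^2$.

Suppose that along a subsequence $\sup_r|\PP(X\le\alpha r+\beta)-\FG(r)|=o(\e^2)$ for some $\alpha,\beta$ depending on $N$. By Theorem~\ref{t:A}(b), $\FG(\alpha r+\beta)=\FG(r)+O(\e^2)$. Evaluating at $r=0$ and $r=1$ gives $|\alpha-1|+|\beta|=O(\e^2)$. Along a further subsequence, locally uniformly,
\[
\PP(X\le r)=\FG(r)+\e^2(c_1+c_2r)\FG'(r)+o(\e^2).
\]
Comparison with \eqref{weak} shows that $J+\frac{\pi^2}{12}\FG''-(c_1+c_2r)\FG'$ is constant. It tends to $0$ at $+\infty$, so it vanishes. By (B1) this gives $J=O(r^{3/2}(1-\FG))$, which contradicts \eqref{J}. \qed

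\section{Details in the proof of Theorem~\ref{t:B}}\label{s:B}

In Sections \ref{s:inj} and \ref{s:fin} the sequences in $\X$ are fixed, and constants may depend on them.

\subsection{Proof of Proposition~\ref{p:types}(a)}\label{s:inj}
We recover $x$ from the behavior of $\EE e^{sL_x}$ as $s\to+\infty$. Suppose that $L_x\overset d=\alpha L_{x'}+\beta$ with $\alpha>0$. By symmetry we may assume $x\ne0$. We use the notation of Lemma~\ref{l:res}.

\subsubsection*{Step 1: the lower points are negligible}
Let $\mathcal N_r$ be the number of points above $r\ge0$, and let $s\ge2$. Move the vertical part of $\mathcal C_z$ to $\Re z=0.6s$. Lemma~\ref{l:cont}(a,b) then gives $\|K_x^r\|_1\le Cs\,\Phi(0.6s)e^{-0.6sr}$. Since $\EE\binom{\mathcal N_r}2\le\|K_x^r\|_1^2$,
\[
\EE\sum_{i\ge2}e^{s\lambda_i}\le m_x(1)+\int_0^\infty se^{sr}\,\EE\binom{\mathcal N_r}2\,dr\le Cs^2\Phi(0.6s)^2 .
\]
The function $U(s)/s$ increases, and hence so does $s^{-2}\ln\Phi(s)$. Thus $\Phi(0.6s)^2\le\Phi(s-B)^{0.8}$ for fixed $B$ and large $s$. From \eqref{mexp} we obtain
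\begin{equation}\label{Lexp}
s\,\EE e^{sL_x}=\sum_{b_j<B}Q_j(s)+O\big(s\,\Phi(s-B)\big).
\end{equation}
We shall also use that
\begin{equation}\label{four}
(\ln\Phi)''''(z)=-6\sum_jk_j(z+b_j)^{-4}.
\end{equation}

\subsubsection*{Step 2: the case $x'=0$}
By (B1) and Laplace's method, $\EE e^{sL_0}\asymp s^{-3/2}e^{s^3/12}$. Together with \eqref{Q} and \eqref{Lexp}, this gives
\[
\eta(s):=\ln\Phi(s-b_1)-\frac{\alpha^3s^3}{12}-\beta s=-\tfrac12\ln s-(k_1-1)\ln U(s)+O(1).
\]
So $\eta=O(\ln s)$ and $\eta\to-\infty$. But $\eta''''\le0$ by \eqref{four}, which contradicts Lemma~\ref{l:mono}.

\subsubsection*{Step 3: the case $x'\ne0$}
Put $\tilde\Phi(z)=e^{\beta z}\Phi_{x'}(\alpha z)$, and define $\tilde U,\tilde b_j,\tilde k_j,\tilde Q_j$ from $\tilde\Phi$ as before. After a change of variables, \eqref{Q} and \eqref{Lexp} also hold with tildes, and the left side of \eqref{Lexp} is the same.

Taking $B$ just above $b_1$, and similarly for $\tilde b_1$, gives $Q_1(s)/\tilde Q_1(s)=1+O(e^{-cs})$ as $s\to+\infty$. By \eqref{Q}, $\ln(Q_1/\tilde Q_1)$ is holomorphic and $O(|s|^3)$ for large $s$ in $|\arg s|<2\pi/3$. Lemma~\ref{l:PL} gives $Q_1=\tilde Q_1$. Taking the logarithmic derivative of \eqref{Q}, we get $U(s)\sim\tilde U(s)$.

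Suppose that $Q_i=\tilde Q_i$ for $i<j$, and put $D_j=s\,\EE e^{sL_x}-\sum_{i<j}Q_i$. By \eqref{Lexp} and Lemma~\ref{l:res}, the ratio $\ln|D_j/Q_1|/U(s)$ tends to $b_1-b_j$ if $\Phi$ has a $j$th zero, and to $-\infty$ if it does not. The same holds with tildes. So either both functions have a $j$th zero or neither does. In the first case $b_j-b_1=\tilde b_j-\tilde b_1$, and the argument above gives $Q_j=\tilde Q_j$. Moreover, $|Q_j(s+b_j-b_1)/Q_1(s)|\asymp U(s)^{k_j-k_1}$ gives $k_j-k_1=\tilde k_j-\tilde k_1$. By induction these relations hold for all $j$.

By symmetry assume $l=k_1-\tilde k_1\ge0$. Put $\eta(s)=\ln\Phi(s-b_1)-\ln\tilde\Phi(s-\tilde b_1)$. The identity $Q_1=\tilde Q_1$ and \eqref{four} give
\[
\eta(s)=-l\ln U(s)+O(1),\qquad \eta''''(s)=-6l\sum_j(s+b_j-b_1)^{-4}\le0 .
\]
Lemma~\ref{l:mono} forces $l=0$. Then $\eta$ is a bounded polynomial, and so $\tilde\Phi(z)=C\Phi(z+\tilde b_1-b_1)$.

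To the right of its largest zero, each of $\Phi$ and $\tilde\Phi$ has a logarithm whose second derivative is strictly increasing and vanishes at $0$. Hence $\tilde b_1=b_1$ and $\tilde\Phi=\Phi$. The first and third derivatives of the logarithm at $0$ give $\beta=0$ and $\alpha=1$. Comparing zeros gives $x'=x$. \qed

\subsection{Proof of Proposition~\ref{p:types}(b)}\label{s:fin}
We first show that $t^2m_x(t)\to0$ as $t\to0$. By \eqref{m},
\[
t^2m_x(t)=\frac1{2\pi\I}\int_{\mathcal V}\frac{\Phi(\omega/t+t)}{\Phi(\omega/t)}\,d\omega ,
\]
and Lemma~\ref{l:cont}(c) provides a dominating function. Let $A=\int y^{-1}\nu_x(dy)\in[1,\infty]$. If $A=\infty$, the same lemma shows that the integrand tends to $0$. If $A<\infty$, then $U(z)/z\to A$ as $z\to\infty$ in $|\arg z|\le2\pi/3$. The integrand then tends to $e^{A\omega}$, whose integral over $\mathcal V$ is $0$.

Let $Z=\sum_ie^{s\lambda_i}\xi_i$. Use Jensen's inequality and $\ln(1+y)\le y^t/t$ with $t=1/\ln u$. As $u\to\infty$,
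\[
-\ln\EE e^{-uZ}\le\EE\sum_i\ln(1+ue^{s\lambda_i})\le t^{-1}u^tm_x(st)=o\big((\ln u)^3\big).
\]
If $\ln Z$ were of Tracy--Widom type, (B2) would give
\[
\EE e^{-uZ}\le e^{-\sqrt u}+\PP(\ln Z\le-\tfrac12\ln u)\le Ce^{-c(\ln u)^3}.
\]
This is a contradiction. \qed

\subsection{Proof of Proposition~\ref{p:weak}}
We show that the first Wiener chaos of $\Zsd$ dominates.

\subsubsection*{Step 1: the second moment}
Give the Brownian motions variance $\beta$. Let $Z_n(t)$ be $e^{-\beta t/2}$ times the partition function on the first $n$ lines at time $t$, and let $Z_0=0$. Then
\[
dZ_n=(a_nZ_n+Z_{n-1})\,dt+\sqrt\beta\,Z_n\,d\mathsf B_n,\qquad Z_n(0)=\mathbf 1_{n=1},
\]
with independent standard Brownian motions $\mathsf B_n$. The mean $f_n=\EE Z_n$ is the convolution of the functions $e^{a_mt}\mathbf 1_{t\ge0}$, $m\le n$.

For $n\ge n'$, the moments $u_{n,n'}=\EE Z_nZ_{n'}$ solve the triangular system
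\begin{align*}
\dot u_{n,n'}&=(a_n+a_{n'})u_{n,n'}+u_{n-1,n'}+u_{n,n'-1}\qquad(n>n'),\\
\dot u_{n,n}&=(2a_n+\beta)u_{n,n}+2u_{n,n-1}.
\end{align*}
We claim that $u_{n,n'}=v_{n,n'}$ for $n\ge n'$, where
\[
v_{n,n'}(t)=f_n(t)f_{n'}(t)+\beta\int_0^te^{\beta y}f_n(t-y)f_{n'}(t+y)\,dy .
\]
This is the usual Bethe ansatz argument, as in \cite[Chapter 6]{BC}. The initial values agree, and $v_{1,1}=e^{(2a_1+\beta)t}$. For $n\ge2$ we have $f_n(0)=0$, so $v_{n,n'}$ satisfies the first equation for every $n'$. With $\varphi(y)=f_n(t-y)f_n(t+y)$,
\[
v_{n-1,n}-v_{n,n-1}=-\beta\int_0^te^{\beta y}\varphi'(y)\,dy=\beta v_{n,n}.
\]
This turns the first equation at $n'=n$ into the second, and the claim follows.

Write $\Zsd/\EE\Zsd=1+\sum_{k\ge1}I_k$ for the Wiener chaos expansion at $\beta=1$. For general $\beta$ the $k$th term is $\beta^{k/2}I_k$. With $f=f_N$ and $\mathcal G(y)=f(\tau-y)f(\tau+y)/f(\tau)^2$, comparing powers of $\beta$ gives
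\[
V:=\EE I_1^2=\int_0^\infty \mathcal G(y)\,dy,\qquad \sum_{k\ge2}\EE I_k^2=\int_0^\infty(e^y-1)\,\mathcal G(y)\,dy .
\]

\subsubsection*{Step 2: the size of $V$}
Since $d_*\ge1/\sigma\to\infty$, we have $\sigma^3\sim\frac12\sum_md_m^{-2}$. Let $\tilde\theta>\max_ma_m$ solve $\sum_m(\tilde\theta-a_m)^{-1}=\tau$. The inequalities $1/y<\Psi'(y)<1/(y-1)$ for $y>1$ give $\theta-1<\tilde\theta<\theta$.

The function $\mathcal G$ is unchanged if $f$ is replaced by $\tilde f(t)=e^{-\tilde\theta t}f(t)\prod_m(\tilde\theta-a_m)$. This is the density of a sum of independent exponential variables. It is log-concave, with mean $\tau$ and variance $\sum_m(\tilde\theta-a_m)^{-2}\sim2\sigma^3$. By (A3),
\[
V=\frac{(\tilde f*\tilde f)(2\tau)}{2\tilde f(\tau)^2}\asymp\sigma^{3/2}.
\]

\subsubsection*{Step 3: conclusion}
The function $\mathcal G$ is even and log-concave, with $\mathcal G(0)=1$. So $y\,\mathcal G(y)\le V$, and $\mathcal G(y)\le e^{-y/(eV)}$ for $y\ge eV$. It follows that $\sum_{k\ge2}\EE I_k^2=O(V^2)$. Thus $(\Zsd/\EE\Zsd-1)/\sqrt V$ is the standard Gaussian variable $I_1/\sqrt V$ plus an error that tends to $0$ in $L^2$. Since $V\to0$, the variable $Y=(\Fsd-\ln\EE\Zsd)/\sqrt V$ is asymptotically standard Gaussian.

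It remains to show that $\Var Y\to1$. The inequality $\ln y\le y-1$ shows that $Y_+^2$ is uniformly integrable. The free energy is a convex function of the Brownian paths, so by (A1) the distribution function of $Y$ is log-concave. Its convergence at two points then gives a uniform exponential lower tail. Hence $Y^2$ is uniformly integrable and $\Var\Fsd\sim V$. \qed

\section{Appendix}

\subsection{Facts on log-concave functions}
\begin{itemize}
\item[(A1)] Marginals of log-concave functions are log-concave \cite{Pre}. Consequently a convex function of a log-concave random vector has a log-concave distribution function. By finite-dimensional approximation the same holds for $\Fsd$ as a function of the Brownian paths.
\item[(A2)] Suppose a density $p$ on $\R^n$ satisfies $p(u\vee v)p(u\wedge v)\ge p(u)p(v)$. Then increasing functions are nonnegatively correlated under $p$ \cite{KR}. Functions of one coordinate and log-concave functions of a difference of two coordinates satisfy this inequality, and so do their products.
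\item[(A3)] A log-concave density on $\R$ with variance $v^2$ takes a value in $[1/(8v),1/v]$ at its mean \cite[Lemma 5.5]{LV}.
\item[(A4)] If $h$ is log-concave and integrable on $(0,\infty)$, then $p\mapsto\Gamma(p)^{-1}\int_0^\infty t^{p-1}h(t)\,dt$ is log-concave on $(0,\infty)$ \cite{Borell}.
\end{itemize}

\subsection{Facts on the Tracy--Widom law}
\begin{itemize}
\item[(B1)] $\FG'>0$ on $\R$. As $r\to+\infty$, $1-\FG(r)\sim e^{-4r^{3/2}/3}/(16\pi r^{3/2})$, and $\FG^{(l)}(r)=O(r^{l/2}(1-\FG(r)))$ for $l=1,2$. These follow from the Painlev\'e II representation \cite{TW}.
\item[(B2)] $\FG(-R)\le Ce^{-R^3/12}$ for $R\ge0$ \cite{BBD}.
\item[(B3)] Let $\varkappa(r)<1$ be the largest eigenvalue of the Airy kernel on $L^2(r,\infty)$. Then $\ln(1-\varkappa(r))\sim-\frac{2\sqrt2}3|r|^{3/2}$ as $r\to-\infty$ \cite{Bot}. In particular $\|(1-K_0^r)^{-1}\|\le Ce^{Cr_-^2}$ for all real $r$.
\end{itemize}

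\subsection{Two lemmas of analysis}

\begin{lemma}\label{l:mono}
If $\eta''''\le0$ on a half-line $(s_0,\infty)$ and $\eta(s)=O(\ln s)$, then $\eta$ is nondecreasing.
\end{lemma}

\begin{proof}
A monotone derivative of $\eta$ must tend to $0$, since otherwise $|\eta|$ would grow at least linearly. So in turn $\eta'''\ge0$, $\eta''\le0$ and $\eta'\ge0$.
\end{proof}

\begin{lemma}\label{l:PL}
Let $h$ be holomorphic and polynomially bounded in $\{|s|>R,\ |\arg s|<2\pi/3\}$. If $h(s)=O(e^{-cs})$ as $s\to+\infty$, then $h\equiv0$.
\end{lemma}

\begin{proof}
For large $n$, the function $\hat h(v)=(1+v)^{-n}h(2R+v^{5/4})$ is bounded on $\Re v\ge0$. On the positive axis it decays faster than any exponential. Fix $A>0$, and apply the Phragm\'en--Lindel\"of principle to $e^{Av}\hat h(v)$, first in the two quadrants and then in the half-plane. This gives $|e^{Av}\hat h(v)|\le\sup_{\I\R}|\hat h|$. Let $A\to\infty$.
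\end{proof}

\end{document}
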